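\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{mathtools,amssymb,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\NL}{\mathrm{NL}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\sx}{\mathsf x}
\newcommand{\sn}{\mathsf n}
\newcommand{\sy}{\mathsf y}
\newcommand{\se}{\mathsf e}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfi}{\mathsf i}
\newcommand{\sm}{\mathsf m}

\begin{document}
\title[Classification of bubbling rates]{Classification of bubbling rates for the $1$-equivariant harmonic map heat flow and the radial energy-critical heat equation in low dimensions}
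\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite-time singularity of the finite-energy $1$-equivariant harmonic map heat flow from $\R^2$ to $\mathbb S^2$ concentrates at the scale $c(T_+-t)^k|\log(T_+-t)|^{-2k/(2k-1)}$ for some integer $k\geq1$. For the radial energy-critical heat equation in dimensions $3,4,5$, with no bound assumed on the $\dot H^1$ norm, every type II blow-up is carried by one bubble whose rate belongs to an explicit discrete list. These are the rates predicted by van den Berg--Hulshof--King and Filippas--Herrero--Vel\'azquez. For global one-bubble solutions with a power-law initial tail, we also establish the scale laws predicted by Fila--King.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the $1$-equivariant harmonic map heat flow
\begin{equation}\tag{HMHF}\label{HM}
v_t=v_{rr}+\frac1rv_r-\frac{\sin 2v}{2r^2}
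\end{equation}
and the radial energy-critical nonlinear heat equation
\begin{equation}\tag{NLH}\label{NLH}
u_t=u_{rr}+\frac{d-1}ru_r+|u|^{\frac4{d-2}}u,\qquad d\in\{3,4,5\}.
\end{equation}
The maximal interval of existence is $[0,T_+)$. We put $D=(d-2)/2$ and assign $(d,D)=(4,1)$ to \eqref{HM}.

T.~Kim \cite{Kim} showed that finite-energy solutions of \eqref{HM} and $\dot H^1$-bounded solutions of \eqref{NLH} form at most one bubble. The only information given there on its scale is $\lambda(t)\ll\min\{\sqrt{T_+-t},\sqrt t\}$, and the law of $\lambda$ is left open. Theorems~\ref{thm:HM} and \ref{thm:NLH} determine this law at every finite-time bubbling singularity and remove the boundedness hypothesis. Theorem~\ref{thm:global} treats global solutions.

\subsection{The equivariant harmonic map heat flow}

Let $\cE_{\ell,m}$ be the set of $v$ with $\int_0^\infty(v_r^2+r^{-2}\sin^2v)r\,dr<\infty$, $v(0)=\ell\pi$ and $v(\infty)=m\pi$. Set $\|h\|_\cE^2=\int_0^\infty(h_r^2+r^{-2}h^2)r\,dr$ and $Q(r)=2\arctan r$.

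Finite-time blow-up was discovered by Chang, Ding and Ye \cite{CDY}. Van den Berg, Hulshof and King \cite{BHK} predicted a discrete family of rates by matched asymptotics, and Rapha\"el and Schweyer \cite{RS1,RS2} constructed solutions with these rates. For general solutions, Jendrej and Lawrie \cite{JL} proved a continuous-in-time bubble decomposition, which \cite{Kim} reduces to one bubble. On the disk, van der Hout \cite{vdH} excluded finite-time bubble trees, and Angenent, Hulshof and Matano \cite{AHM} obtained the bound $\lambda=o(T_+-t)$. We show that the predicted list is complete.

\begin{thm}[Blow-up rates for \eqref{HM}]\label{thm:HM}
Let $v$ solve \eqref{HM} with $v_0\in\cE_{\ell,m}$ and $T_+<\infty$. There are a sign $\iota$, a map $v^*\in\cE_{0,m-\ell-\iota}$, an integer $k\ge1$ and $c>0$ such that, as $t\to T_+$,
\[
\|v(t)-\ell\pi-\iota Q(\cdot/\lambda(t))-v^*\|_\cE\to0,\qquad
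\lambda(t)=\frac{c\,(T_+-t)^k}{|\log(T_+-t)|^{\frac{2k}{2k-1}}}.
\]
\end{thm}

\subsection{The radial energy-critical nonlinear heat equation}

Let $W(r)=(1+\frac{r^2}{d(d-2)})^{-D}$ and $W_\lambda=\lambda^{-D}W(\cdot/\lambda)$. A finite-time blow-up is of \emph{type I} if $\|u(t)\|_{L^\infty}\lesssim(T_+-t)^{-D/2}$ near $T_+$, and of \emph{type II} otherwise. Discrete type II rates were derived formally by Filippas, Herrero and Vel\'azquez \cite{FHV}, and examples were constructed in \cite{Sch,PMW5,Ha5,PMWZZ}. Both the soliton resolution of Aryan \cite{Ar} and its refinement in \cite{Kim} assume a uniform $\dot H^1$ bound. The next theorem does not.

\begin{thm}[Classification for radial \eqref{NLH}]\label{thm:NLH}
Let $d\in\{3,4,5\}$ and let $u\in C([0,T_+);\dot H^1(\R^d))$ be any maximal radial solution of \eqref{NLH}.

\emph{(Finite-time blow-up case)} If $T_+<\infty$, then either the blow-up is of type I, or there are a sign $\iota$, an integer $k\geq1$ and $c>0$ such that, with
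\begin{equation}\label{rates}
\lambda(t)=c\begin{cases}(T_+-t)^{2k},&d=3,5,\\
(T_+-t)^k|\log(T_+-t)|^{-\frac{2k}{2k-1}},&d=4,\end{cases}
\end{equation}
we have, for every $R>0$, as $t\to T_+$,
\[
\lambda(t)^D\|u(t)\|_{L^\infty}\to1,\qquad
\|\nabla(u(t)-\iota W_{\lambda(t)})\|_{L^2(|x|\le R\sqrt{T_+-t})}\to0 .
\]
If $u$ is bounded in $\dot H^1$, the second alternative holds and $u(t)-\iota W_{\lambda(t)}$ converges in $\dot H^1(\R^d)$.

\emph{(Global case)} If $T_+=\infty$, then $u$ is bounded in $\dot H^1$. Moreover, either $u(t)\to0$ in $\dot H^1$, or $u(t)-\iota W_{\lambda(t)}\to0$ in $\dot H^1$ for a sign $\iota$ and a continuous scale $\lambda(t)=o(\sqrt t)$.
\end{thm}

\subsection{The scale of a global solution}

At infinite time the scale depends on the tail of the datum. Fila and King \cite{FK} conjectured that positive threshold solutions of \eqref{NLH} with tail $r^{-\gamma}$ have a scale comparable to the function $\lambda_\gamma(t)$ in the following table.
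\[
\begin{array}{c|ccc}
&D<\gamma<2&\gamma=2&\gamma>2\\\hline
d=3&t^{1-\gamma}&t^{-1}(\log t)^2&t^{-1}\\
d=4&t^{1-\gamma/2}/\log t&1&1/\log t\\
d=5&t^{2-\gamma}&(\log t)^2&1
\end{array}
\]
Particular solutions with such scales were constructed in \cite{PMW3,WZZ4,LWZZ}, and in \cite{WZZ} for \eqref{HM}. We prove that these laws are forced.

\begin{thm}[Global scale laws]\label{thm:global}
Consider a global solution of \eqref{HM} or \eqref{NLH} in the energy class that has one bubble. Normalize it so that $\iota=1$ for \eqref{NLH} and $v_0\in\cE_{0,1}$ for \eqref{HM}. Put $w=u$, respectively $w=(\pi-v)/r$. Suppose that $w_0=w(0)$ satisfies
\[
w_0(r)=(A+o(1))r^{-\gamma},\qquad w_0'(r)=O(r^{-\gamma-1})\qquad(r\to\infty)
\]
for some $\gamma>D$ and $A\in\R$. Then $c=\lim_{t\to\infty}\lambda(t)/\lambda_\gamma(t)$ exists in $[0,\infty)$.
\begin{enumerate}
\item If $\gamma\le2$, then $A\ge0$, and $c=CA^2$ for $d=3,5$, while $c=CA$ for $d=4$. Here $C>0$ depends only on $\gamma$ and the model.
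\item If $\gamma>2$ and $w_0\geq0$, then $c>0$.
\end{enumerate}
\end{thm}

\subsection{Discussions on the results}

\begin{rem}[Method and its sources]
The common notation for the two models comes from \cite{Kim}. Our functional $J$ is a Gaussian, one-scale version of the corrected two-scale functional used there, which builds on \cite{CMR,KM}. Self-similar variables are used as in Giga--Kohn \cite{GK1,GK2}, and a dominant mode is selected in the spirit of \cite{FiKo,MZ}. Convex weights are a classical tool in unique continuation \cite{AN,KT}. The decay argument in Section~\ref{sec:global} is a form of Fourier splitting \cite{Scho}, and pointwise bounds like \eqref{apriori} go back to Matano--Merle \cite{MM}.

The new ingredients are a closed system for the modes of the remainder, valid with no prior knowledge of the rate, and the exclusion of vanishing to infinite order.
\end{rem}

\begin{rem}[Sharpness]
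Every $k$ occurs for \eqref{HM} \cite{RS2}, and for \eqref{NLH} when $d=3$ \cite{PMWZZ} or $d=5$ \cite{Ha5}. For $d=4$, the case $k=1$ is constructed in \cite{Sch}. In dimension six there is a type II solution with a bubble on top of a type I profile \cite{Ha6}. Theorem~\ref{thm:NLH} excludes this for radial solutions when $d\le5$.
\end{rem}

\begin{rem}[Higher equivariance and dimension]
Energy-bounded symmetric solutions are classified by K.~Kim--Merle \cite{KM} for $D>2$ and by Jeong--T.~Kim \cite{JK} for $D=2$; all of them are global. Miura, Takahashi and Zhou \cite{MTZ} exclude type II blow-up for $d\ge7$ without symmetry.
\end{rem}

\begin{rem}[What is not proved]
Without an $\dot H^1$ bound, our finite-time description is local, and we do not exclude a simultaneous singularity away from the origin. For global solutions we do not treat tails that are not asymptotic to a power. When $c=0$ in Theorem~\ref{thm:global}, we do not identify the faster rate.
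\end{rem}

\subsection{Statement of the one-bubble resolution}

We use the following result.

\begin{prop}[{\cite[Theorems 1.1 and 1.2]{Kim}}]\label{prop:Kim}
Let $v$ solve \eqref{HM} with $v_0\in\cE_{\ell,m}$, or let $u$ be an $\dot H^1$-bounded radial solution of \eqref{NLH}. Either $T_+=\infty$ and $v-\ell\pi\to0$ in $\cE$, respectively $u\to0$ in $\dot H^1$, or there are a sign $\iota$ and a continuous scale $\lambda=o(\min\{\sqrt{T_+-t},\sqrt t\})$ such that
\[
\|v-\ell\pi-\iota Q(\cdot/\lambda)-v^*\|_\cE\to0,\quad\text{respectively}\quad\|u-\iota W_\lambda-u^*\|_{\dot H^1}\to0 .
\]
Here $v^*\in\cE_{0,m-\ell-\iota}$ and $u^*\in\dot H^1$, and both vanish if $T_+=\infty$.
\end{prop}

\subsection{Strategy of the proof}

In self-similar variables, with $s=-\log(T_+-t)$, we write the solution as $W_\nu+h$, where $\nu=\lambda/\sqrt{T_+-t}\to0$. Suitable Laguerre coefficients of $h$ satisfy $\dot a_j+\omega_ja_j\approx0$, with $\omega_j=j+\frac34$ for $d=3,5$ and $\omega_j=j+\frac12$ for $d=4$. An energy inequality controls the high modes, and a Carleman estimate shows that $h$ cannot decay faster than every exponential. Hence one mode $a_n$ dominates.

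Testing the equation against the scaling direction ties $\nu$ to this mode. We get $\nu^{1/2}\sim|a_n|$ for $d=3,5$. For $d=4$ we get $\nu|\log\nu|\sim|a_n|$, and the bubble shifts $\omega_n$ by $1/(2|\log\nu|)$. This yields \eqref{rates} with $k=n+1$.

The estimates hold for any terminal time $T$ in the self-similar change of variables. Letting $T\to\infty$ gives the almost conserved quantity behind Theorem~\ref{thm:global}. Taking $T<T_+$ shows that a bubble cannot persist on a nonzero background, which removes the $\dot H^1$ bound.

\section{Notation and preliminaries}

\subsection{Notation}

Let $p=1+2/D$ and $\jp r=(1+r^2)^{1/2}$. Put $\delta=1$ if $d=4$ and $\delta=0$ otherwise. We write $(F,G)=\int_0^\infty FG\,r^{d-1}dr$, with norm $\|\cdot\|_2$. The smooth cutoff $\chi\geq0$ equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and $\chi_R=\chi(\cdot/R)$. For all other profiles, $F_\lambda=\lambda^{-D}F(\cdot/\lambda)$ and $\Lambda F=DF+rF'$.

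For \eqref{HM} take $\ell=0$, $u=v/r$, $W=Q/r$ and $f(z)=z-\frac12\sin2z$. For \eqref{NLH} take $f(z)=|z|^{p-1}z$. Both models then read
\begin{equation}\label{eq}
u_t=\Delta u+r^{-D-2}f(r^Du)\quad\text{on }\R^d .
\end{equation}
Solutions are classical and bounded on compact subintervals of $(0,T_+)$. Define
\[
\Phi=\Lambda W,\quad\Psi=D\Phi+\tfrac r2\Phi',\quad V=r^{-2}f'(r^DW),\quad V^\lambda=\lambda^{-2}V(\cdot/\lambda).
\]
The explicit formulas for $W$ give $(\Delta+V)\Phi=0$ and
\[
V\sim\jp r^{-4},\quad|rV'|\lesssim V,\quad|\Psi|\lesssim\jp r^{-d},\quad\Phi=c_*r^{-2D}+O(r^{-d})\quad(r\ge1),
\]
where $c_*=2$ for \eqref{HM} and $c_*<0$ for \eqref{NLH}. If $u=W_\lambda+g$, then
\begin{equation}\label{geq}
g_t=(\Delta+V^\lambda)g+\frac{\lambda_t}\lambda\Phi_\lambda+\NL,\qquad|\NL|\lesssim(V^\lambda)^{1-D/2}g^2+|g|^p .
\end{equation}
For \eqref{HM}, this bound follows from $|f(a+b)-f(a)-f'(a)b|\lesssim|\sin a|b^2+|b|^3$ and $\sin Q=r\Phi$.

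Fix $Z\in C_c^\infty(0,\infty)$ with $(Z,\Phi)=1$. Suppose that $\lambda^Du(t,\lambda\,\cdot)\to W$ locally uniformly on $(0,\infty)$ as $t\to T_+$. By the implicit function theorem, we may change $\lambda$ by a factor $1+o(1)$ so that, near $T_+$,
\begin{equation}\label{orth}
\lambda\in C^1,\qquad(g,Z_\lambda)=0 .
\end{equation}

Finally, let $\rho=e^{-y^2/4}$ and $\jp{F,G}=(F,G\rho)$, with norm $\|\cdot\|$. The operator $L=-\Delta+\frac y2\partial_y+D$ is self-adjoint for this product. Set $\|h\|_{H^1_\rho}^2=\|h'\|^2+D\|h\|^2=\jp{Lh,h}$. Conjugation by $\rho^{1/2}$ turns $L$ into a harmonic oscillator. With the Hardy and radial Sobolev inequalities, this gives
\begin{equation}\label{gauss}
\begin{gathered}
\|(y+y^{-1})h\|+\sup_y y^De^{-y^2/8}|h|\lesssim\|h\|_{H^1_\rho},\\
\|\jp y^2h\|+\|h'/y\|\lesssim\|Lh\| .
\end{gathered}
\end{equation}

\subsection{Preliminary estimates}

The first lemma is a weighted variant of \cite[Lemma 2.3]{Kim}.

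\begin{lem}[Coercivity]\label{lem:coer}
If $g\in\dot H^1\cap\dot H^2$ is radial and $(g,Z_\lambda)=0$, then
\[
\|\Delta g\|_2+\lambda^{3/4}\|(\lambda+r)^{-11/4}g\|_2\lesssim\|(\Delta+V^\lambda)g\|_2 .
\]
\end{lem}

\begin{proof}
Take $\lambda=1$ and $F=(\Delta+V)g$. Let $\tilde\Phi$ be a homogeneous solution with $r^{d-1}(\Phi\tilde\Phi'-\Phi'\tilde\Phi)=1$. It is bounded at infinity, and $|\tilde\Phi|\sim r^{-2D}$ near zero. Put
\[
g_0=\tilde\Phi\int_0^r\Phi Fx^{d-1}dx-\Phi\int_1^r\tilde\Phi Fx^{d-1}dx .
\]
By Cauchy--Schwarz, $|g_0|\lesssim r^{-1/2}\|F\|_2$ for $r\le1$ and $|g_0|\lesssim r^{(1-D)_+}(\log2r)^{1/2}\|F\|_2$ for $r\ge1$. Hence $\|\jp r^{-11/4}g_0\|_2\lesssim\|F\|_2$.

The homogeneous solution $g-g_0$ is $o(r^{-2D})$ at zero, so it is a multiple of $\Phi$. By orthogonality it equals $-(g_0,Z)\Phi$. This proves the weighted bound, and $\Delta g=F-Vg$ gives the other one.
\end{proof}

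\begin{lem}[Nonlinear estimates]\label{lem:NL}
Let $R\in\{1,\infty\}$ and let $g\in C^1[0,\infty)$ satisfy $r^D|g|\le\eta\lesssim1$ for $r<R$. Put
\[
n_R=\|V^\lambda g\|_{L^2(r<R)}+\|g'/r\|_{L^2(r<R)}+\mathbf 1_{R=1}|g(1)|.
\]
Then $\|\NL\|_{L^2(r<R)}\lesssim\eta n_R$ and $\int_0^Rg^2r^{D-1}dr\lesssim\eta^{2-D}n_R^D$. If $R=1$, this integral is also $O(n_1^2)$.
\end{lem}

\begin{proof}
All norms are taken over $r<R$. Integrating $r^{d-1}|g|^{2p}$ by parts gives
\[
\||g|^p\|_{L^2}^2\lesssim\mathbf 1_{R=1}|g(1)|^{2p}+\eta^{p-1}\||g|^p\|_{L^2}\|g'/r\|_{L^2},
\]
so $\||g|^p\|_{L^2}\lesssim\eta^{2/D}n_R$. The first claim follows from H\"older's inequality, because $(V^\lambda)^{1-D/2}g^2=(V^\lambda|g|)^{1-D/2}(|g|^p)^{D/2}$.

For $\epsilon\le R$, Hardy's inequality gives $\int_0^\epsilon g^2r^{D-1}dr\lesssim\epsilon^Dg(\epsilon)^2+\epsilon^{2-D}n_R^2$. The integral over $(\epsilon,R)$ is $O(\eta^2\epsilon^{-D})$. Choose $\epsilon=\min\{R,\eta/n_R\}$ for the second claim and $\epsilon=1$ for the third.
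\end{proof}

\section{Modulation analysis}

Let $u=W_\lambda+g$ solve \eqref{eq} and satisfy \eqref{orth}. For a terminal time $T$, not necessarily $T_+$, set
\[
\tau=T-t,\quad s=-\log\tau,\quad y=\frac r{\sqrt\tau},\quad\nu=\frac\lambda{\sqrt\tau},\quad h=\tau^{D/2}g,\quad b=\frac{\dot\nu}\nu-\frac12 .
\]
A dot denotes $d/ds$. With $\NL$ now formed from $(\nu,h)$, equation \eqref{geq} becomes
\begin{equation}\label{heq}
h_s=-(L-V^\nu)h+\tfrac D2h+b\Phi_\nu+\NL,\qquad(L-V^\nu)\Phi_\nu=\Psi_\nu .
\end{equation}
In this section we work on an interval of $s$ on which
\begin{equation}\tag{H}\label{H}
\sup_{y\ge1}|h|\le B,\qquad\eta\coloneqq\nu^{1/2}+\sup_{y>0}y^D\jp y^{-D-3}|h|\le\eta_0 .
\end{equation}
Here $\eta_0=\eta_0(B)$ is small. Constants may depend on $B$, but not on $T$. Define
\begin{gather*}
X=\|h\|_{H^1_\rho},\qquad Y=\|Lh\|+\nu^{3/4}\|(\nu+y)^{-11/4}h\|,\\
\cH=\jp{(L-V^\nu)h,h},\qquad\cI=\int_0^\infty h^2y^{D-1}\jp y^{D+2}\rho\,dy .
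\end{gather*}
These definitions and \eqref{gauss} give $\|h\|\lesssim\eta$, $X+\|V^\nu h\|\lesssim Y$, and
\begin{equation}\label{Hsize}
|\cH|\lesssim\min\{X^2,\|h\|Y\},\qquad\cH\ge-\jp{V^\nu h,h}\ge-C\eta^2 .
\end{equation}
From Lemma~\ref{lem:NL} and \eqref{H},
\begin{equation}\label{NLs}
\|\mathbf 1_{y\le1}\NL\|\lesssim\eta Y,\quad\mathbf 1_{y\ge1}|\NL|\lesssim h^2,\quad\cI\lesssim\min\{Y^2,\eta^{2-D}Y^D\}.
\end{equation}

\subsection{Energy and modulation estimates}

\begin{lem}[Energy estimates]
Under \eqref{H},
\begin{gather}
\nu^2|b|\lesssim\min\{\eta,\ \nu Y,\ \nu^{D/2}\cI^{1/2}\},\label{b}\\
|\partial_sX^2|\lesssim Y^2,\qquad\dot\cH+cY^2\le C\|h\|^2 .\label{energy}
\end{gather}
For smooth $\theta$ compactly supported in the time interval,
\begin{equation}\label{cacc}
\int\theta^2Y^2ds\lesssim\int(\theta^2+\dot\theta^2)\|h\|^2ds .
\end{equation}
\end{lem}

\begin{proof}
Differentiating \eqref{orth} gives
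\[
\frac{\lambda_t}\lambda\big[\lambda^2-(g,(\Lambda Z)_\lambda)\big]=-(g,(\Delta+V^\lambda)Z_\lambda)-(\NL,Z_\lambda).
\]
On $\operatorname{supp}Z_\lambda$ we have $|g|\lesssim\eta\lambda^{-D}$ and $|\NL|\lesssim\lambda^{-2}|g|$. Thus $\nu^2|b|=|\lambda\lambda_t|\lesssim\nu^{-1}\|h\|_{L^2(\operatorname{supp}Z_\nu)}$, which implies \eqref{b}.

By Cauchy--Schwarz,
\begin{gather*}
|\jp{\Psi_\nu,h}|\lesssim\nu^2X,\qquad|\jp{V^\nu\Phi_\nu,h}|\lesssim\nu Y,\qquad\jp{V^\nu h,h}\lesssim\nu XY,\\
\jp{V^\nu h,h}\lesssim\eta\nu^{5/4}Y\|(\nu+y)^{-5/4}y^{-D}\jp y^{D+3}\|\lesssim\eta\nu Y .
\end{gather*}
Since $\|h_s-b\Phi_\nu\|\lesssim Y$, $L\Phi_\nu=\Psi_\nu+V^\nu\Phi_\nu$ and $\nu|b|\lesssim Y$, the bound on $\partial_sX^2=2\jp{h_s,Lh}$ follows.

Put $F=(L-V^\nu)h$. Lemma~\ref{lem:coer} applied to $\chi h$ gives $Y\lesssim\|F\|+X$. As $X^2\le\|h\|Y$, we get $Y\lesssim\|F\|+\|h\|$. Moreover,
\[
\tfrac12\dot\cH=-\|F\|^2+\tfrac D2\cH+b\jp{\Psi_\nu,h}+\jp{\NL,F}-\tfrac12\jp{(\partial_sV^\nu)h,h},
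\]
where $|\partial_sV^\nu|\lesssim(1+|b|)V^\nu$. The last four terms are $O(\eta Y^2+\|h\|Y)$, which proves \eqref{energy}. For \eqref{cacc}, multiply the second inequality of \eqref{energy} by $\theta^2$, integrate by parts, and use \eqref{Hsize}.
\end{proof}

We next test the equation against the scaling direction. Put
\[
\vartheta=(1-D)_+,\qquad\varsigma=1-\tfrac D2-\vartheta=\begin{cases}1/4,&d=3,5,\\1/2,&d=4.\end{cases}
\]
Let $\zeta=\rho$ for $d=3,4$, and $\zeta(y)=\frac1{2\sqrt\pi}\int_y^\infty x^2e^{-x^2/4}dx$ for $d=5$. Then $\zeta(0)=1$, $\zeta+|\zeta'|/y\lesssim\jp y\rho$, and
\begin{equation}\label{zeta}
\zeta''+\Big(\frac{1-2D}y+\frac y2\Big)\zeta'+\vartheta\zeta=0 .
\end{equation}
With $\phi^\nu=\nu^{-D}\Phi_\nu$, define
\[
\Gamma(\nu)=\int_0^\nu\xi^{D-1}(\phi^\xi,\phi^\xi\zeta)\,d\xi,\qquad K=(h,\phi^\nu\zeta),\qquad J=\Gamma(\nu)-K .
\]
Since $|\phi^\nu|\lesssim(\nu+y)^{-2D}$, we have $|K|\lesssim\min\{\eta,X\}$. For $d=3,4,5$ respectively, $(\phi^\xi,\phi^\xi\zeta)$ equals
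\[
c_*^2\sqrt\pi+O(\xi),\qquad c_*^2|\log\xi|+\mathrm{const}+O(\xi),\qquad\xi^{-1}\|\Phi\|_2^2+O(1).
\]
Consequently $\frac12\nu\Gamma'-\varsigma\Gamma=-\frac\delta2c_*^2\nu+O(\nu^{3/2})$ and, for some $c_\Gamma>0$,
\begin{equation}\label{Gamma}
\Gamma(\nu)=\begin{cases}c_\Gamma\nu^{1/2}+O(\nu^{3/2}),&d=3,5,\\c_*^2\nu|\log\nu|+O(\nu),&d=4.\end{cases}
\end{equation}

\begin{prop}[Scale identity]
Under \eqref{H},
\begin{equation}\label{J}
\dot J-\varsigma J=-\tfrac\delta2c_*^2\nu+O(\nu^{3/2}+\cI).
\end{equation}
\end{prop}

\begin{proof}
Let $\psi=\nu^{-D}\Psi_\nu$. Then $y\partial_y\phi^\nu=-2D\phi^\nu+2\psi$ and $\nu\partial_\nu\phi^\nu=-2\psi$. Integrating by parts in \eqref{heq} and using \eqref{zeta}, we find
\[
\dot K=\varsigma K+b\nu\Gamma'(\nu)+(\NL,\phi^\nu\zeta)+\big(h,\psi(4\zeta'/y-2b\zeta)\big).
\]
We have $|\NL|\lesssim y^{D-2}h^2$ for $y\le1$, so the third term is $O(\cI)$ by \eqref{NLs}. Since $|\psi|\lesssim\nu^2(\nu+y)^{-d}$, Cauchy--Schwarz and \eqref{b} bound the last term by
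\[
C(1+|b|)\nu^{2-D/2}\cI^{1/2}\lesssim\nu^{4-D}+\cI .
\]
Finally, $b\nu\Gamma'=\partial_s\Gamma(\nu)-\frac12\nu\Gamma'$.
\end{proof}

Let $\mathsf L_j^\alpha$ denote the Laguerre polynomials. For $j\ge0$, let $e_j$ be the positive multiple of
\[
\mathsf L_j^{D}(y^2/4)\quad(d=4,5),\qquad y^{-1}\mathsf L_{j+1}^{-1/2}(y^2/4)\quad(d=3)
\]
with $\|e_j\|=1$. On $y>0$ we have $(L-\frac D2)e_j=\omega_je_j$, where $\omega_j=j+1-\varsigma$.

For $d=4,5$, the $e_j$ form the radial eigenbasis of $L$. For $d=3$, the functions $ye_j$ and a constant form the Neumann eigenbasis of $-\partial_y^2+\frac y2\partial_y$ in $L^2((0,\infty),\rho\,dy)$. For $d=4$, the identities $\mathsf L^1_j=\sum_{i\le j}\mathsf L_i^0$ and $\|\mathsf L_j^1(y^2/4)\|^2=8(j+1)$ give
\begin{equation}\label{ell}
\jp{y^{-2},e_j}=(2j+2)^{-1/2}.
\end{equation}
Set $h_j=\jp{h,e_j}$, $\omega_{-1}=-\varsigma$, and
\begin{gather*}
a_j=\frac{h_j}{\sqrt{j+1}}-\frac{\delta c_*\nu}{\sqrt2\,(j+1)}\quad(j\ge0),\qquad a_{-1}=\frac{\delta\sqrt2}{c_*}J,\\
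S_M=\sum_{j=-1}^{M-1}a_j^2+M^{-3}Y^2 .
\end{gather*}

\begin{prop}[Mode equations]
Assume \eqref{H}. For $j\ge0$,
\begin{equation}\label{modes}
\dot a_j+\omega_ja_j=-\frac{\delta c_*}{\sqrt2}\nu+R_j,\qquad\sum_{j\ge0}R_j^2\lesssim\eta^2Y^2 .
\end{equation}
If $d=4$, then for all integers $M\geq1$,
\begin{equation}\label{nusum}
\sqrt2c_*\nu|\log\nu|=\sum_{j=-1}^{M-1}a_j+O\big(\nu\log2M+\min\{M^{-1/2}X,M^{-1}Y\}\big).
\end{equation}
For $d=3,4,5$ and $1\le M\le|\log\nu|^3$,
\begin{equation}\label{system}
X^2\lesssim M^2S_M,\qquad\sum_{j=-1}^{M-1}|\dot a_j+\omega_ja_j|^2\lesssim\Big(M^3\eta^2+\frac{M^2}{|\log\nu|^2}\Big)S_M .
\end{equation}
The constants do not depend on $M$.
\end{prop}

\begin{proof}
\textbf{Step 1. Proof of \eqref{modes}.} Integration by parts gives
\begin{equation}\label{bdry}
\jp{(L-\tfrac D2)h,e_j}=\omega_jh_j+\mathbf 1_{d=3}\,h(0)\,(ye_j)(0).
\end{equation}
For $d=3$, comparing $h(0)$ with the average of $h$ over $[\nu,2\nu]$ and using $\|h'/y\|\lesssim Y$ gives $|h(0)|\lesssim\nu^{1/2}Y$.

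We argue by duality. Let $e=\sum_{j\ge0}x_j(j+1)^{-1/2}e_j$ be a finite sum with $\sum x_j^2=1$. For $d=4,5$, $e$ is bounded in $H^1_\rho$. For $d=3$, $ye$ is bounded in $H^1(\rho\,dy)$, so $|ye|\lesssim1$ on $[0,1]$. In all cases,
\[
\|\jp ye\|\lesssim1,\qquad\|(\nu+y)^{-1}e\|\lesssim\nu^{-1/2}.
\]
The boundary term in \eqref{bdry} thus contributes $O(\nu^{1/2}Y)$. Also,
\begin{align*}
|\jp{V^\nu h,e}|&\lesssim\nu^{-1/2}\|(\nu+y)V^\nu h\|\lesssim\nu^{1/2}Y,\\
|\jp{\NL,e}|&\lesssim\eta Y+\sup_{y\ge1}(y^{-3}|h|)\,\|y^2h\|\,\|ye\|\lesssim\eta Y .
\end{align*}
Let $\Phi^\circ=\Phi-c_*r^{-2D}$. Then $r\Phi^\circ\in L^2$, and also $\Phi^\circ\in L^2$ if $d=3$. Hence $|b\jp{\Phi^\circ_\nu,e}|\lesssim|b|\nu^{3/2}\lesssim\nu^{1/2}Y$.

There remains $c_*b\nu^D\jp{y^{-2D},e}$. It vanishes for $d=3$ by orthogonality, and is $O(\nu^{1/2}Y)$ for $d=5$. For $d=4$ we compute it from \eqref{ell} and $b\nu=\dot\nu-\nu/2$. The correction in $a_j$ cancels $\dot\nu$ and leaves $-c_*\nu/\sqrt2$.

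\textbf{Step 2. Proof of \eqref{nusum} and \eqref{system}.} We have $X^2\sim\sum_{j\ge0}(j+1)h_j^2$; for $d=3$ this follows from $X^2=\int|(yh)'|^2\rho\,dy$. In that dimension, the trace bound in Step 1 gives $\sum_j(ye_j)(0)^2/(j+1)<\infty$. Therefore \eqref{bdry} implies
\begin{equation}\label{tail}
\sum_{j\ge M}(j+1)h_j^2\lesssim(M^{-1}+\mathbf 1_{d=3}\nu)Y^2 .
\end{equation}
If $d=4$, then $|\phi^\nu-c_*y^{-2}|\lesssim\nu^2y^{-2}(\nu+y)^{-2}$, so
\[
K=c_*\sum_{j\ge0}(2j+2)^{-1/2}h_j+O(\nu).
\]
Insert this in $\Gamma=J+K$, use \eqref{Gamma}, and apply Cauchy--Schwarz to the terms $j\ge M$. This proves \eqref{nusum}.

For $M\le|\log\nu|^3$, it follows that $\delta\nu^2\lesssim M|\log\nu|^{-2}S_M$. By \eqref{tail}, $X^2\lesssim M^2S_M+\delta M\nu^2$. By \eqref{modes}, \eqref{J} and \eqref{NLs}, the sum in \eqref{system} is $O(\eta^2Y^2+\delta M\nu^2)$. These three bounds give \eqref{system}.
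\end{proof}

\subsection{The blow-up rate}

\begin{prop}\label{prop:rate}
Suppose that $T=T_+<\infty$, that \eqref{H} holds for all large $s$, and that $\eta\to0$. Then $X\to0$, and $\lambda$ is given by \eqref{rates} up to a factor $1+o(1)$.
\end{prop}

\begin{proof}
\textbf{Step 1. Monotone quantities and exponential decay.} For $n\ge-1$ and $M>n+1$, put
\[
\cQ_n=\sum_{n<j<M}a_j^2-\sum_{-1\le j\le n}a_j^2+M^{-3}\cH .
\]
Let $\alpha\in[\omega_n+\frac14,\omega_n+\frac34]$. By \eqref{Hsize}, \eqref{energy} and \eqref{system},
\[
\dot\cQ_n+2\alpha\cQ_n\le-\frac12\sum_{j<M}a_j^2-cM^{-3}Y^2+\Big(\frac{C(n+2)}M+o(1)\Big)S_M .
\]
Thus, for each fixed $M$ large in terms of $n$, and all large $s$,
\begin{equation}\label{mono}
\dot\cQ_n+2\alpha\cQ_n\le-cS_M .
\end{equation}

Take $n=-1$ and $\alpha=0$, which is allowed in each dimension. Since $\cQ_{-1}\ge-C\eta^2\to0$, integration gives
\[
\mu(s)^2\coloneqq\int_s^\infty Y^2ds'\lesssim\cQ_{-1}(s)\lesssim X^2+\delta\nu^2 .
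\]
In particular $\cQ_{-1}\geq0$. As $X\lesssim Y\in L^2$, \eqref{energy} gives $X\lesssim\mu$. Integrating $|\dot\nu-\nu/2|\lesssim Y$ from infinity gives $\nu\lesssim\mu$, so $\mu$ never vanishes. In the same way, \eqref{J} gives
\begin{equation}\label{Jint}
|J(s)|\lesssim\int_s^\infty e^{-\varsigma(s'-s)}(\delta\nu+\nu^{3/2}+Y^2)\,ds' .
\end{equation}
Hence $\Gamma(\nu)=J+K\lesssim\mu$, so $\delta\nu|\log\nu|\lesssim\mu$. It follows that $\mu\sim X\lesssim Y$.

Let $\sigma=-\log\mu$. Then $2\dot\sigma=Y^2/\mu^2\gtrsim1$, and
\begin{equation}\label{sizes}
\begin{gathered}
|\log\nu|\gtrsim\sigma\gtrsim s,\qquad\delta\nu+|a_{-1}|\lesssim\mu/\sigma,\\
\sum_{j\ge-1}a_j^2\lesssim\mu^2,\qquad\eta\lesssim\sigma^{-3/2}.
\end{gathered}
\end{equation}
For the last bound, use \eqref{gauss} where $y^2\le4\sigma$ and $|h|\le B$ elsewhere.

\textbf{Step 2. No decay of infinite order.} Suppose that $\mu$ decays faster than every exponential. Put $I(s)=\int_s^\infty\sigma^{-5/2}ds'$. We claim that
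\begin{equation}\label{claim}
I\lesssim\sigma^{-3}\quad\text{for large }s .
\end{equation}
This gives $-\dot I\gtrsim I^{5/6}$. Then $I$ vanishes in finite time, which is absurd.

To prove \eqref{claim}, fix a large $s_1$ and use a subscript $1$ for values at $s_1$. We may assume $I_1\ge\sigma_1^{-3}$. For a small fixed $\epsilon>0$, set
\[
M=\lfloor\epsilon I_1^{-1/2}\rfloor,\qquad\varpi=M^3\sigma^{-5/2}+M\sigma^{-3/2}.
\]
For large $s_1$ we have $1\le M\le\sigma_1^{3/2}$ and $\int_{s_1}^\infty\varpi\le2\epsilon^2M$. The function $\varpi$ decreases, and $M^2\sigma^{-2}\le\varpi$. By \eqref{system} and \eqref{sizes},
\begin{equation}\label{carlin}
\mu^2\lesssim M^2S_M,\qquad\sum_{j<M}|\dot a_j+\omega_ja_j|^2\lesssim\varpi S_M\qquad\text{on }[s_1,\infty).
\end{equation}
Define $\varphi$ by $\varphi(s_1)=0$, $\dot\varphi(s_1)=\epsilon M$ and $\ddot\varphi=\varpi/\epsilon$. Then $\epsilon M\le\dot\varphi\le3\epsilon M$. Put $\mathcal S=\int\varpi e^{2\varphi}S_M$. This and the next integrals are over $[s_1,\infty)$, and they converge by the assumed decay.

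For $\tilde a=e^\varphi a_j$, we have
\[
e^{2\varphi}|\dot a_j+\omega_ja_j|^2=|\partial_s\tilde a+(\omega_j-\dot\varphi)\tilde a|^2\ge(\omega_j-\dot\varphi)\,\partial_s\tilde a^2 .
\]
Integrating by parts, summing over $j<M$ and using \eqref{carlin}, we obtain
\[
\frac1\epsilon\int\varpi e^{2\varphi}\sum_{j<M}a_j^2\lesssim M\mu_1^2+\mathcal S .
\]
Since $Y^2=-\partial_s\mu^2$ and $\dot\varpi\le0$, another integration by parts gives
\[
M^{-3}\int\varpi e^{2\varphi}Y^2\le2\mu_1^2+6\epsilon M^{-2}\int\varpi e^{2\varphi}\mu^2\le2\mu_1^2+C\epsilon\mathcal S .
\]
For small $\epsilon$ these two inequalities imply $\mathcal S\lesssim M\mu_1^2$.

Now $\varpi\ge\sigma^{-3/2}\ge\mu$ and $\int_s^\infty\mu Y^2=\frac23\mu(s)^3$. Thus, for $s\ge s_1$,
\[
e^{2\epsilon M(s-s_1)}\mu(s)^3\le CM^4\mu_1^2\le\mu_1 .
\]
That is, $3\sigma(s)\ge\sigma_1+2\epsilon M(s-s_1)$. Inserting this in the definition of $I_1$ yields
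\[
I_1\lesssim(\epsilon M)^{-1}\sigma_1^{-3/2}\lesssim\epsilon^{-2}I_1^{1/2}\sigma_1^{-3/2},
\]
which is \eqref{claim}.

\textbf{Step 3. The dominant mode.} Apply \eqref{mono} with the two extreme values of $\alpha$. For each $n$, one of the following holds for all large $s$:
\begin{align*}
&\text{(a)}\quad\cQ_n\ge0\quad\text{and}\quad\mu^2\lesssim\cQ_n\lesssim e^{-2(\omega_n+3/4)s};\\
&\text{(b)}\quad\cQ_n<0\quad\text{and}\quad\mu^2\gtrsim-\cQ_n\gtrsim e^{-2(\omega_n+1/4)s}.
\end{align*}
The two bounds on $\mu$ are incompatible, so the alternative does not depend on $M$. By Step 1, (a) holds for $n=-1$. By Step 2, it fails for some $n$.

Let $n\ge0$ be the first index satisfying (b). With a common $M$,
\[
\mu^2\lesssim\cQ_{n-1}=\cQ_n+2a_n^2\le2a_n^2 .
\]
Thus $|a_n|\sim\mu$ and $\sigma\sim s$. The function $s^{-3/2}Y/\mu\le s^{-3/2}(1+2\dot\sigma)$ is then integrable, as one sees by integrating by parts. Hence \eqref{modes} and \eqref{sizes} give
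\begin{equation}\label{logan}
\partial_s\log|a_n|=-\omega_n-\frac{\delta c_*\nu}{\sqrt2\,a_n}+(\text{an integrable function}).
\end{equation}
The middle term is $O(1/s)$. Therefore, for large $s$ and $s'$,
\[
e^{\omega_ns'}\mu(s')\lesssim(s/s'+s'/s)^Ce^{\omega_ns}\mu(s).
\]
The right side of the equation in \eqref{modes} has $L^1(s,s+1)$ norm $O(\mu(s)/s)$, uniformly in $j$. Integrate that equation forward from a fixed time if $j>n$, and backward from infinity if $j<n$. Since $|\omega_j-\omega_n|\ge1$, we obtain
\begin{equation}\label{others}
\sup_{j\ne n}|a_j|\lesssim\mu/s .
\end{equation}
The case $j=-1$ is contained in \eqref{sizes}.

\textbf{Step 4. The case $d=4$.} Use \eqref{others} in \eqref{nusum} with $M=\lceil s^{2/3}\rceil$. This gives
\[
\sqrt2c_*\nu|\log\nu|=a_n(1+O(s^{-1/3})),
\]
and hence $|\log\nu|=\omega_ns+O(\log s)$. The middle term of \eqref{logan} is thus $-\frac1{(2n+1)s}+O(s^{-4/3})$. Integrating, we find for some $c>0$ that
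\[
\nu=(c+o(1))\,e^{-(n+1/2)s}s^{-1-\frac1{2n+1}} .
\]
Since $\lambda=e^{-s/2}\nu$, this is \eqref{rates} with $k=n+1$.

\textbf{Step 5. The cases $d=3,5$.} By \eqref{logan}, $e^{\omega_ns}a_n$ has a nonzero limit. So $e^{\omega_ns}h$ is bounded in $H^1_\rho$, and by \eqref{others} it converges weakly to a nonzero multiple of
\[
h_\infty=e_n\quad(d=5),\qquad h_\infty=e_n-y^{-1}(ye_n)(0)\quad(d=3).
\]
For $d=3$, the coefficient of $y^{-1}$ is forced by $h_\infty\in H^1_\rho$. By dominated convergence, $\|y(\phi^\nu-c_*y^{-2D})\zeta/\rho\|\to0$. Hence $e^{\omega_ns}K$ tends to a nonzero multiple of $\int_0^\infty h_\infty\zeta\,y\,dy$.

This integral is not zero. For $d=3$ it equals $-\sqrt\pi\,(ye_n)(0)$. For $d=5$, use $(\mathsf L^{1/2}_{n+1})'=-\mathsf L^{3/2}_n$, integrate by parts, and note that $\mathsf L^{1/2}_{n+1}(y^2/4)$ has mean zero for $y^2\rho\,dy$. The result is
\[
\int_0^\infty\mathsf L_n^{3/2}(y^2/4)\,\zeta\,y\,dy=2\mathsf L_{n+1}^{1/2}(0)\ne0 .
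\]
By \eqref{Jint}, $J=O(\mu^{3/2})$. So $e^{\omega_ns}\Gamma(\nu)$ has a nonzero limit, and \eqref{Gamma} gives $\lambda=(c+o(1))e^{-2(n+1)s}$. This is \eqref{rates} with $k=n+1$.
\end{proof}

The next lemma supplies \eqref{H} without an $\dot H^1$ bound. It is proved in Section~\ref{sec:last}.

\begin{lem}[Unconditional decomposition]\label{lem:uncond}
Let $u$ be as in Theorem~\ref{thm:NLH}. If $T_+=\infty$, then $u$ is bounded in $\dot H^1$. If $T_+<\infty$ and the blow-up is of type II, then, after a change of sign, there is a scale $\lambda$ that satisfies the hypotheses of Proposition~\ref{prop:rate} and $\lambda^D\|u\|_{L^\infty}\to1$.
\end{lem}

\begin{proof}[Proof of Theorems~\ref{thm:HM} and \ref{thm:NLH} assuming Lemma~\ref{lem:uncond}]
In the finite-time case of Proposition~\ref{prop:Kim}, normalize $\iota=1$ and $\ell=0$, and impose \eqref{orth}. By the radial Sobolev inequality, $y^Dh=r^Dg$ converges uniformly in $r$ to $v^*$, respectively $r^Du^*$. This limit is bounded and tends to zero at the origin. So \eqref{H} holds with $\eta\to0$, and Proposition~\ref{prop:rate} applies. For a general type II solution it applies by Lemma~\ref{lem:uncond}.

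Replacing $\lambda$ by its leading term changes $W_\lambda$ by $o(1)$ in $\dot H^1$, which gives the stated convergences. The global case of Theorem~\ref{thm:NLH} follows from Lemma~\ref{lem:uncond} and Proposition~\ref{prop:Kim}.
\end{proof}

\section{Proof of Theorem~\ref{thm:global}}\label{sec:global}

Write $u=W_\lambda+g$ with \eqref{orth}, and put
\[
\sx=\|\nabla g\|_2,\quad\sn=\|\Delta g\|_2+\lambda^{3/4}\|(\lambda+r)^{-11/4}g\|_2,\quad\sfi=\int_0^\infty g^2r^{D-1}dr .
\]
We have $\sup r^D|g|\lesssim\sx\to0$ and $\lambda=o(\sqrt t)$. Lemmas~\ref{lem:coer} and \ref{lem:NL}, and the proofs of \eqref{b} and \eqref{energy} without the Gaussian weight, give for large $t$
\begin{equation}\label{flat}
\begin{gathered}
\|\NL\|_2\lesssim\sx\sn,\qquad\sn\sim\|u_t\|_2,\qquad\sfi\lesssim\sx^{2-D}\sn^D,\\
|\lambda_t|\lesssim\sn,\qquad|\partial_t\sx^2|\lesssim\sn^2 .
\end{gathered}
\end{equation}
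The energy of the solution exceeds that of the bubble by $O(\sx^2)$. By the energy identity and \eqref{flat},
\[
\cD(t)\coloneqq\int_t^\infty\sn^2dt'\sim\sx^2 .
\]

Let $\tilde W=W$ for \eqref{NLH} and $\tilde W=\pi/r-W$ for \eqref{HM}. In both cases $w$ solves \eqref{eq} in distributions, $|w|\lesssim r^{-D}$, and
\begin{equation}\label{w}
g=-\operatorname{sgn}(c_*)(w-\tilde W_\lambda),\qquad0<\tilde W=\tfrac{|c_*|}Dr^{-2D}+O(r^{-d})\quad(r\geq1).
\end{equation}

\begin{lem}[Decay]\label{lem:decay}
Let $0<\beta<\min\{1,\gamma-D\}$. Put $\beta_1=\beta$ if $d=3$ and $\beta_1=\beta/2$ otherwise. Then $\cD\lesssim t^{-\beta}$ and $\lambda\lesssim t^{1/2-\beta_1}$.
\end{lem}

\begin{proof}
Let $z=e^{t\Delta}z_0$, where $z_0=-\operatorname{sgn}(c_*)(1-\chi)w_0$, and let $\se=t^{-\beta/2}$. Since $\nabla z_0\in L^{d/(D+1+\beta)}$,
\[
\|\nabla z\|_2+t^{1/2}\|\Delta z\|_2+t^{D/2}\|z\|_{L^\infty}\lesssim\se .
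\]
Set $\delta'=\mathbf 1_{d\le4}$, $\tilde g=g-z$ and $q=\tilde g-\frac{\delta'}D\Phi_\lambda$. By \eqref{w} and $u(t)-u_0\in L^2$, we have $q\in L^2$. Moreover,
\[
q_t=\Delta\tilde g+F+\NL,\qquad F=V^\lambda g+\tfrac{\lambda_t}\lambda\Xi_\lambda,
\]
where $\Xi=\frac2D\Psi$ if $d\le4$ and $\Xi=\Phi$ if $d=5$. In each case $\Xi\in L^2$.

For $d\le4$ we have $\Phi\notin L^2$, while $\|\tilde g\|_{L^2(r\le R\lambda)}=o(\lambda)$ for fixed $R$. Hence $\delta'\lambda=o(\|q\|_2)$. Next, $\|F\|_2\lesssim\sn$ and $\|F\|_{L^2(r\ge R\lambda)}\le o_{R\to\infty}(1)\sn$. We also have
\begin{gather*}
\|q\|_{L^2(r\le R\lambda)}\lesssim R\lambda(\delta'+\sx+\se),\\
(\Delta\tilde g,q)\le\tfrac{\delta'}D(\tilde g,V^\lambda\Phi_\lambda)\le C\delta'(\lambda\sn+\lambda^D\|z\|_{L^\infty}).
\end{gather*}
With $\sy=t^{-1/2}\|q\|_2$ and $\sfp=t^{1/2}\sn$, these bounds give
\begin{equation}\label{yineq}
t\partial_t\sy^2+\sy^2\le o(1)\,\sfp(\sy+\sx+\se)+C\delta'(\lambda/\sqrt t)^D\se .
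\end{equation}

For $R\gg\lambda$ we have $|(\Phi_\lambda,\Delta\chi_R)|\sim\lambda^D$. Pairing $q$ with $\Delta\chi_R$ therefore yields
\begin{equation}\label{lamR}
\delta'(\lambda/R)^D\lesssim R^{-1}\|q\|_2+\min\{R\|\Delta\tilde g\|_2,\|\nabla\tilde g\|_2\}.
\end{equation}
By Plancherel's theorem and $\|\Delta\Phi_\lambda\|_{L^1}\lesssim\lambda^D$,
\[
\|\nabla\tilde g\|_2\lesssim R\|\Delta\tilde g\|_2+\|\nabla e^{R^2\Delta}\tilde g\|_2\lesssim R\|\Delta\tilde g\|_2+R^{-1}\|q\|_2+\delta'(\lambda/R)^D .
\]
Taking $R=\epsilon\sqrt t$, we get $\sx+\delta'(\lambda/\sqrt t)^D\lesssim\epsilon\sfp+\epsilon^{-1}\sy+\se$. Fix $\epsilon$ so small that $\cD\le\frac12\sfp^2+C(\sy^2+\se^2)$, and recall that $t\cD'=-\sfp^2$.

Choose $\beta'\in(\beta,1)$ and then $\epsilon'>0$ small. By \eqref{yineq} and Young's inequality,
\[
(t\partial_t+\beta')(\sy^2+\epsilon'\cD)\le Ct^{-\beta}
\]
for large $t$. Hence $\sy^2+\cD\lesssim t^{-\beta}$. The bound on $\lambda$ follows from \eqref{lamR} with $R=\sqrt t$ if $d=3$. If $d=4,5$, it follows by integrating $|\lambda_t|\lesssim\sn$ over dyadic intervals.
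\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
\textbf{Step 1. An almost conserved quantity.} Define
\[
G=\int_0^\lambda\xi^{D-1}(\phi^\xi)^2d\xi-g\phi^\lambda,\qquad\cB_T(t)=(G,\zeta(\cdot/\sqrt\tau))=\tau^{1-D/2}J .
\]
Hypothesis \eqref{H} holds when $t$ is large and $\lambda/\sqrt\tau$ is small. There $\cI\lesssim\tau^{D/2}\sfi$, and \eqref{J} reads
\begin{equation}\label{B}
\partial_t(\tau^{-\vartheta}\cB_T)=-\frac{\delta c_*^2}2\frac\lambda\tau+O(\tau^{\varsigma-7/4}\lambda^{3/2}+\tau^{-\vartheta}\sfi).
\end{equation}
By \eqref{w}, for $r\ge\lambda$,
\begin{equation}\label{Gtail}
r^{d-1}G=(|c_*|+O(\lambda^2r^{-2}))\,rw+O(\lambda^{D+2}r^{-2D-1}).
\end{equation}

Fix a large $t_0$ and let $\tau_0=T-t_0$. Test $w_t=\Delta w+O(r^{-D-2})$ over $[0,t_0]$ against $(1-\chi)r^{-2D}\zeta(r/\sqrt{\tau_0})$. For $r\ge2$, the Laplacian of this function is $O(r^{-2D}\min\{\tau_0^{-1},r^{-2}\})$. With \eqref{Gtail} and dominated convergence, we obtain, as $T\to\infty$,
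\[
\cB_T(t_0)=|c_*|\int_0^\infty(1-\chi)w_0\,\zeta(r/\sqrt{\tau_0})\,r\,dr+C(t_0)+o(1).
\]
Let $m_\gamma(T)$ be $T^{1-\gamma/2}$, $\log T$ or $1$, according as $\gamma<2$, $\gamma=2$ or $\gamma>2$. If $\gamma\le2$, then $\cB_T(t_0)/m_\gamma(T)\to\cM_\infty$, where
\[
\cM_\infty=|c_*|A\int_0^\infty y^{1-\gamma}\zeta\,dy\quad(\gamma<2),\qquad\cM_\infty=\tfrac12|c_*|A\quad(\gamma=2).
\]
If $\gamma>2$, then $\cM(t_0)=\lim_{T\to\infty}\cB_T(t_0)$ exists, and \eqref{B} gives
\begin{equation}\label{Mvar}
|\cM(t')-\cM(t)|\lesssim\int_t^{t'}\sfi\qquad(t\le t').
\end{equation}
By \eqref{flat} and Lemma~\ref{lem:decay}, $\int_\Theta^{2\Theta}\sfi\lesssim\Theta^{1-D/2-\beta}$. For $\gamma>2$ we may take $\beta>1-D/2$, so $\cM_\infty=\lim_{t\to\infty}\cM(t)$ exists.

\textbf{Step 2. Integration.} Let $\beta_*=\min\{\gamma,2\}-D$, so that $m_\gamma(T)\gtrsim T^{1-D/2-\beta_*/2}$. If $d=3$, take $\alpha=\frac45\beta_*$ and $\beta=\frac{13}{20}\beta_*$. If $d=4,5$, take any $\alpha\in(0,\beta_*/4]$ and $\beta=\beta_*-\alpha/4$. Lemma~\ref{lem:decay} applies, and
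\begin{equation}\label{expo}
\alpha<2\beta_1,\qquad3\beta_1-\alpha>\beta_*,\qquad2\alpha\varsigma+\beta>\beta_*,\qquad2\beta>\beta_* .
\end{equation}
Put $\tau_1=T^{1-\alpha}$ and $t_1=T-\tau_1$. The first inequality ensures \eqref{H} on $[t_0,t_1]$ for large $T$.

Integrate \eqref{B} over this interval and multiply by $T^\vartheta$. The errors satisfy
\begin{align*}
T^\vartheta\int_{t_0}^{t_1}\tau^{\varsigma-7/4}\lambda^{3/2}dt&\lesssim T^{1-D/2-(3\beta_1-\alpha)/2},\\
T^\vartheta\tau_1^\varsigma|K(t_1)|\lesssim T^\vartheta\tau_1^\varsigma\sx(t_1)&\lesssim T^{1-D/2-(2\alpha\varsigma+\beta)/2},\\
T^\vartheta\int_{t_0}^{t_1}\tau^{-\vartheta}\sfi\,dt&\lesssim\sum_{t_0/2\le2^i\le T}2^{i(1-D/2-\beta)} .
\end{align*}
The last line uses H\"older's inequality and $2\vartheta<2-D$. By \eqref{expo}, all three are $o(m_\gamma(T))$; when $\gamma>2$ we let $t_0\to\infty$ after $T\to\infty$. Thus
\begin{equation}\label{law}
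T^\vartheta\tau_1^\varsigma\,\Gamma\Big(\frac{\lambda(t_1)}{\sqrt{\tau_1}}\Big)+\frac{\delta c_*^2}2\int_{t_0}^{t_1}\frac{\lambda\,dt}{T-t}=(\cM_\infty+o(1))\,m_\gamma(T).
\end{equation}
Changing $t_0$ alters the integral by $O(1/T)$, so $t_0$ can now be fixed. The left side is positive, so $\cM_\infty\ge0$. Also $t_1/T\to1$, and $t_1$ takes all large values.

For $d=3,5$, \eqref{law} and \eqref{Gamma} give $\lambda/\lambda_\gamma\to(\cM_\infty/c_\Gamma)^2$.

For $d=4$, the first term of \eqref{law} is $(c_*^2+o(1))\lambda\log(\sqrt{\tau_1}/\lambda)$, evaluated at $t_1$. Taking $\alpha=\beta_*/4$, the logarithm is $\gtrsim\log T$. Hence
\[
\lambda(t)\lesssim(\cM_\infty+o(1))\,m_\gamma(t)/\log t,
\]
which settles the case $\cM_\infty=0$. Otherwise, let $\alpha$ be small. The last bound shows that the integral in \eqref{law} is at most $(C\alpha+o(1))m_\gamma(T)$. The first term is then comparable to $m_\gamma(T)$, which forces
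\[
\log(\sqrt{\tau_1}/\lambda(t_1))=\big(\tfrac12(\beta_*-\alpha)+o(1)\big)\log T .
\]
Letting $\alpha\to0$, we obtain $\lambda/\lambda_\gamma\to2\cM_\infty/(c_*^2\beta_*)$. This proves the existence of $c$, and assertion (1).

\textbf{Step 3. Positivity.} Let $\gamma>2$ and $w_0\ge0$. We must show that $\cM_\infty\ne0$. By the maximum principle $w\ge0$, so the source term in its equation is nonnegative and $w\ge e^{t\Delta}w_0$. Hence
\begin{equation}\label{mlow}
\sm(t)\coloneqq\int_0^\infty w\,r\,dr\gtrsim t^{-D}.
\end{equation}

For fixed $R\geq1$, the region $r\le R\lambda$ contributes at least $(c'-o(1))\lambda^{2-D}$ to $\cM=\int Gr^{d-1}dr$, where $c'>0$ does not depend on $R$. It contributes $O_R(\lambda^{2-D})$ to $\sm$. Taking $R$ large and using \eqref{Gtail} on $r\ge R\lambda$, we get $\sm\lesssim\cM$ for large $t$.

Take $T=8\Theta$ and apply \eqref{cacc} on $\Theta/2<t<4\Theta$. We have $y^D|h|\lesssim\Theta^{-\beta/2}$ and, by \eqref{w}, $|h|\lesssim\tau^{D/2}w+\nu^Dy^{-2D}$. With $\cI\lesssim Y^2$, this gives
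\begin{align*}
\int_\Theta^{2\Theta}\sfi\,dt&\lesssim\Theta^{-D/2}\int_{\Theta/2}^{4\Theta}\int_0^\infty h^2y^{2D+1}\jp y^{-D-2}dy\,dt\\
&\lesssim\Theta^{-\beta/2}\int_{\Theta/2}^{4\Theta}(\Theta^{-1}\sm+\Theta^{-D}\lambda^D)\,dt .
\end{align*}
The source term for $w$ has mass $\gtrsim\lambda^D$ on $r\sim\lambda$. Testing the equation against $\chi_{\sqrt\Theta}$ therefore gives $\int_{\Theta/2}^{4\Theta}\lambda^Ddt\lesssim\Theta^D\sup_{t\ge\Theta/2}\sm$.

If $\cM_\infty=0$, these estimates and \eqref{Mvar} yield
\[
\sm(t)\lesssim\int_t^\infty\sfi\lesssim t^{-\beta/2}\sup_{t'\ge t/2}\sm(t').
\]
Since $\sm$ is bounded for large times, iteration shows that it decays faster than every power. This contradicts \eqref{mlow}.
\end{proof}

\section{Proof of Lemma~\ref{lem:uncond}}\label{sec:last}

In this section $u$ solves \eqref{NLH}, and $\mathfrak d(t)=\min\{\sqrt t,\sqrt{T_+-t}\}$. We use three known facts.

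First, let $a\in\R^d$, let $T\le T_+$ be finite, and put $U(s,y)=\tau^{D/2}u(t,a+\sqrt\tau y)$. By \cite[Section 2]{GK2}, the energy
\[
\int_{\R^d}\Big(\frac12|\nabla U|^2+\frac D4U^2-\frac{|U|^{p+1}}{p+1}\Big)\rho\,dy
\]
is nonnegative and nonincreasing, and
\begin{equation}\label{GK}
\int\|U_s\|_{L^2_\rho}^2ds\le C,\qquad\int_{\R^d}(|\nabla U|^2+|U|^{p+1})\rho\,dy\le C(1+\|U_s\|_{L^2_\rho}).
\end{equation}
The constant depends only on a bound for the initial value of this energy. By Hardy's inequality that value is at most $C\|u_0\|_{\dot H^1}^2$, uniformly in $(a,T)$.

Second, the only bounded stationary solutions of the equation for $U$ are $0$ and $\pm(D/2)^{D/2}$ \cite[Theorem 1]{GK1}.

Third, the doubling lemma \cite[Lemma 5.1]{PQS} and interior estimates give a universal $c_1>0$ with the following property. Distances are parabolic. Suppose that $u$ is a classical solution on an open set $\mathcal O$, and that $|u|^{1/D}\operatorname{dist}(\cdot,\partial\mathcal O)>M\ge2$ somewhere. Then there are a point $(t_*,x_*)\in\mathcal O$, at distance $R$ from $\partial\mathcal O$, and $\epsilon<R/M$ such that
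\begin{equation}\label{pick}
|u|\ge\tfrac12\epsilon^{-D}\quad\text{within distance $c_1\epsilon$ of }(t_*,x_*).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:uncond}]
\textbf{Step 1. Pointwise bounds.} Take $\mathcal O=(0,T_+)\times(\R^d\setminus\{0\})$. By radial symmetry, \eqref{pick} holds on a whole spherical shell. Choose $a=x_*$ and $T=t_*+R^2$. Then $\int|U|^{p+1}\rho\gtrsim(R/\epsilon)^{d-1}$ on an $s$-interval of length $\sim(\epsilon/R)^2$. For large $M$, the second bound in \eqref{GK} gives $\int\|U_s\|^2_{L^2_\rho}ds\gtrsim M^{2d-4}$. So $M$ is bounded, by the first. With interior estimates, we obtain
\begin{equation}\label{apriori}
|u|\lesssim\min\{r,\mathfrak d(t)\}^{-D},\qquad|u_r|\lesssim\min\{r,\mathfrak d(t)\}^{-D-1}.
\end{equation}

Fix $0<c_0<\min\{c_1^D/2,\ \max r^DW\}$. Then \eqref{pick} is incompatible with $r^D|u|\le c_0$. Hence
\begin{equation}\label{epsreg}
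r^D|u|\le c_0\ \text{ on }\mathcal O\quad\Longrightarrow\quad|u|\le2^D\operatorname{dist}(\cdot,\partial\mathcal O)^{-D}\ \text{ on }\mathcal O,
\end{equation}
even when $\mathcal O$ meets the axis $r=0$.

If $T_+=\infty$, letting $T\to\infty$ in the weighted energy shows that the usual energy $\int(\frac12|\nabla u|^2-\frac1{p+1}|u|^{p+1})$ stays nonnegative. Thus $\int_0^\infty\|u_t\|_2^2dt<\infty$.

\textbf{Step 2. Limits of rescalings.} Let $t_n\to T_+$ and $0<r_n\le\mathfrak d(t_n)$. Put
\[
u_n(t,r)=r_n^Du(t_n+r_n^2t,r_nr),\qquad|t|\le\tfrac12 .
\]
By \eqref{apriori}, a subsequence converges, with its $r$-derivative, locally uniformly on $[-\frac12,\frac12]\times(0,\infty)$.

Suppose that $r_n=o(\mathfrak d(t_n))$. Then $\partial_tu_n\to0$ in $L^2$ on bounded sets, including the origin. This is clear if $T_+=\infty$. Otherwise it follows from \eqref{GK}, \eqref{apriori} and the identity $u_t=\tau^{-D/2-1}U_s+\Lambda u/(2\tau)$, with $(a,T)=(0,T_+)$. So the limit is stationary. In the Pohozaev identity
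\[
\frac12(r^D\Lambda u_n)^2-\frac{D^2}2(r^Du_n)^2+\frac{|r^Du_n|^{p+1}}{p+1}=\int_0^r\partial_tu_n\,\Lambda u_n\,x^{d-1}dx,
\]
the right side tends to zero in $L^2_t$, by \eqref{apriori}. In the variable $\log r$, the limit of $r^Du_n$ is therefore a zero-energy orbit of $z''=D^2z-|z|^{p-1}z$. Hence the limit of $u_n$ is $0$ or $\pm W_\xi$ for some $\xi>0$.

Suppose that $r_n=\mathfrak d(t_n)$. We claim that the limit is $\kappa(1-t)^{-D/2}$, with a constant $\kappa$ that does not depend on the sequence. If $T_+=\infty$, then $\kappa=0$. Indeed, for fixed $R$ and $t'$,
\[
\limsup_{t\to\infty}t^{-1/2}\|u(t)\|_{L^2(r\le R\sqrt t)}\le\Big(\int_{t'}^\infty\|u_t\|_2^2dt\Big)^{1/2},
\]
and $t'$ is arbitrary. If $T_+<\infty$, then by \eqref{GK} every limit of $U$ is stationary and lies in $H^1_\rho$. It is thus a weak solution across the origin. It is bounded near the origin by \cite{BK}, and elsewhere by \eqref{apriori}. So it is one of the three constants above. The constant is unique because $U(s,1)$ is continuous in $s$.

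\textbf{Step 3. Bubble decomposition.} Choose $\delta_0\in(0,1]$ with $\delta_0^D|\kappa|<c_0$, and consider the roots of $r^D|u|=c_0$ in $(0,\delta_0\mathfrak d(t)]$. The function $r^DW$ crosses the level $c_0$ exactly twice, both times transversally. By Step 2, the roots are $o(\mathfrak d(t))$, and they are simple for $t$ near $T_+$. Locally in time they stay away from $r=0$. They therefore form finitely many continuous curves, which bound a fixed number $N\ge0$ of intervals on which $r^D|u|>c_0$.

Divide the left endpoints of these intervals by the smaller root of $r^DW=c_0$. This defines scales $\lambda_1>\dots>\lambda_N$. By Step 2, $\lambda_j^Du(t,\lambda_j\cdot)\to\iota_jW$ for some signs $\iota_j$, and $\lambda_{j+1}/\lambda_j\to0$. At a scale $o(\mathfrak d)$ that is comparable to no $\lambda_j$, the limit is zero, since a nonzero limit would produce further roots. Consequently, for every $R$,
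\begin{equation}\label{decomp}
\sup_{r\le R\mathfrak d(t)}r^D\Big|u-\sum_{j=1}^N\iota_jW_{\lambda_j}-\kappa\,\mathfrak d(t)^{-D}\Big|\to0\quad\text{as }t\to T_+ .
\end{equation}

\textbf{Step 4. The global case.} By \eqref{decomp} and \eqref{apriori},
\[
|u|^{p+1}\lesssim\begin{cases}\sum_jW_{\lambda_j}^{p+1}+o(1)r^{-2}u^2,&r\le\sqrt t,\\|u_0|^{p+1}+t^{-1}|u-u_0|^2,&r\ge\sqrt t.\end{cases}
\]
For the second line, distinguish the cases $|u|\le2|u_0|$ and $|u|\le2|u-u_0|$. Since $\|u(t)-u_0\|_2^2\lesssim t$, we get $\int|u|^{p+1}\le C+o(1)\|\nabla u\|_2^2$. The energy is nonincreasing, so $u$ is bounded in $\dot H^1$.

\textbf{Step 5. The finite-time case.} If $N=0$, then \eqref{epsreg} on cylinders of radius $\delta_0\mathfrak d(t)/2$, together with \eqref{apriori}, shows that the blow-up is of type I. So $N\ge1$, and we may assume $\iota_N=1$. We claim that $N=1$ and $\kappa=0$.

Suppose not, and let $t_n\to T_+$. Take $r_n=\lambda_{N-1}(t_n)$ if $N\ge2$, and $r_n=\mathfrak d(t_n)$ if $N=1$. The limit $u_\infty$ of $u_n$ is $\iota_{N-1}W$ or $\kappa(1-t)^{-D/2}$, respectively. In both cases it is smooth and bounded, and $u_\infty(0,0)\ne0$. When $N\ge2$, continuity of the roots shows that the rescaled $\lambda_{N-1}$ tends to $1$ uniformly in $|t|\le\frac12$. In both cases the rescaled $\lambda_N$ tends to $0$ uniformly.

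Adjust $\lambda_N$ so that \eqref{orth} holds. We apply Section~3 to $u_n$, with this scale and terminal time $T=0$, on an interval $[s_*,s_*+1]$ with $s_*$ large. By \eqref{apriori}, $B$ can be chosen independently of $n$ and $s_*$. Put
\[
h_\infty=\tau^{D/2}u_\infty(-\tau,\sqrt\tau y),\qquad\epsilon=e^{-Ds_*/2}.
\]
By \eqref{decomp}, $y^D(h-h_\infty)\to0$ uniformly on bounded sets as $n\to\infty$. Thus $\limsup_n\sup_s\eta\lesssim\epsilon$, and \eqref{H} holds for large $n$.

Let $\theta$ be the translate by $s_*$ of a fixed nonzero function in $C_c^\infty(0,1)$. By \eqref{cacc} and \eqref{NLs}, $\limsup_n\int\theta^2\cI\,ds\lesssim\epsilon^2$. Test \eqref{J} against $\theta^2$ and let $n\to\infty$. Since $\Gamma(\nu)\to0$, we get
\[
\Big|\int K_\infty\,(\partial_s\theta^2+\varsigma\theta^2)\,ds\Big|\lesssim\epsilon^2,\qquad K_\infty=c_*\int_0^\infty h_\infty\zeta\,y\,dy .
\]
As $s\to\infty$, $K_\infty=(K_0+o(1))e^{-Ds/2}$, where $K_0=c_*u_\infty(0,0)\int_0^\infty\zeta\,y\,dy\ne0$. The left side therefore equals
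\[
|K_0|\Big(\frac D2+\varsigma\Big)\int\theta^2e^{-Ds/2}ds+o(\epsilon)\gtrsim\epsilon .
\]
This is a contradiction for large $s_*$, and the claim follows.

With $\lambda=\lambda_1$, \eqref{apriori} and \eqref{decomp} now give \eqref{H} for $T=T_+$, with $\eta\to0$. Finally, take $r_n=\lambda(t_n)$. By \eqref{epsreg}, the $u_n$ are uniformly bounded near $(0,0)$, so $u_n(0)\to W$ uniformly on bounded sets. By \eqref{apriori}, $|u_n(0,r)|\lesssim r^{-D}+o(1)$. Hence $\lambda^D\|u\|_{L^\infty}\to W(0)=1$.
\end{proof}

\end{document}
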